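\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\edge}{\operatorname{edge}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\EX}{\mathrm{EX}}
\newcommand{\one}{\mathbf{1}}

\title{Attribute-Efficient Learning of Polynomial Threshold Functions with Nasty Noise: Linear Noise Tolerance and a Tight Sparsity Exponent}
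\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study PAC learning of degree-$d$ polynomial threshold functions (PTFs) that depend on $K$ of $n$ Gaussian attributes, when an adversary replaces an $\eta$ fraction of the sample. The algorithm of Zeng and Shen (2023) reaches error $\epsilon$ with $K^{4d}\log^{5d}n\cdot\poly(1/\epsilon)$ samples if $\eta=O(\epsilon^{d+1})$. For every fixed $d$, we give a polynomial-time algorithm that tolerates $\eta=\Omega(\epsilon)$ and draws $\min\{K^2,n\}^d\log n\cdot\poly(1/\epsilon)$ samples. This noise tolerance is optimal up to a factor depending only on $d$. We also prove that statistical query algorithms with polynomially many queries need the equivalent of $\Omega(\min\{K^2,n\}^d)$ samples at any constant noise rate. The two bounds match up to the factor $\log n$ for all $K$ and $n$. The algorithm rests on: 1) a label-free partition of any dense part of Gaussian space into polynomially many cells that predict the magnitude of an unknown polynomial, and 2) a sparse semidefinite program in which each corrupted sample has a bounded effect.
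\end{abstract}

\section{Introduction}\label{sec:intro}

A degree-$d$ polynomial threshold function (PTF) labels $x\in\R^n$ by the sign of a polynomial of degree at most $d$. It is \emph{$K$-sparse} if the polynomial involves at most $K$ attributes. We write $\calH_{d,K}$ for this class. A learner is \emph{attribute-efficient} if its sample size is polynomial in $K^d$ and $\log n$. We ask how much corruption an efficient learner of this kind can withstand, and how many samples it needs, in the model of \cite{BEK02}.

\begin{definition}[PAC learning with nasty noise]
Let $D$ be a distribution on $\R^n$ and let $f^*\in\calH_{d,K}$. Asked for $N$ samples, the adversary $\EX(\eta)$ forms a set $\bar S$ of $N$ independent pairs $(x,f^*(x))$ with $x\sim D$. Knowing $\bar S$, $f^*$ and the learning algorithm, it replaces at most $\eta N$ pairs arbitrarily and hands over the result $\bar S'$. The learner then runs with fresh random bits. With probability $1-\delta$, its output $\hat f$ must satisfy $\Pr_{x\sim D}(\hat f(x)\ne f^*(x))\le\epsilon$.
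\end{definition}

For fixed $d$ the class has VC-dimension $O(K^d+K\log n)$. Hence empirical risk minimization is attribute-efficient and tolerates $\eta=\Omega(\epsilon)$, but it is not computationally efficient. Zeng and Shen \cite{ZS23} gave an efficient algorithm for Gaussian $D$. Their main theorem states that about $K^{4d}(d\log n)^{5d}/\epsilon^{2d+2}$ samples and $(nd/\epsilon)^{O(d)}$ time suffice when $\eta\le O(\epsilon^{d+1}/d^{2d})$. They leave optimal noise tolerance open. They also suggest $K^{2d}$ as the best possible scaling, on the strength of a lower bound for linear models.

\subsection{Main results}

\begin{assumption}
$D=\mathcal N(0,I_{n\times n})$.
\end{assumption}

\begin{theorem}[Theorem~\ref{thm:main}, informal]\label{thm:informal}
For every $d$ there are $c_d,C_d>0$ and an algorithm that PAC learns $\calH_{d,K}$ whenever $\eta\le c_d\,\epsilon$. It runs in time $n^{O(d)}\epsilon^{-C_d}$ and draws $\min\{K^2,n\}^d\cdot\epsilon^{-C_d}\log n$ samples.
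\end{theorem}

\begin{theorem}[Theorem~\ref{thm:sq}, informal]
Fix $d$ and $\eta>0$. A statistical query (SQ) algorithm that makes $\poly(n)$ queries and learns $\calH_{d,K}$ to error $1/3$ at noise rate $\eta$ needs the precision of $\Omega(\min\{K^2,n\}^d)$ samples.
\end{theorem}

\begin{remark}[Sample complexity]
The factor $K^{4d}\log^{5d}n$ of \cite{ZS23} becomes $K^{2d}\log n$. For $K\le\sqrt n$, the lower bound shows that efficient SQ algorithms cannot improve the exponent $2d$, although the exponent $d$ suffices statistically. For $K\ge\sqrt n$, it shows that sparsity is essentially of no help to them.
\end{remark}

\begin{remark}[Noise tolerance]
No algorithm tolerates $\eta$ above a constant multiple of $\epsilon$ \cite{BEK02}. There is also evidence that $c_d$ must depend on $d$. By Theorem~\ref{thm:sq}(b), an efficient SQ algorithm with $K^{O(d)}$ samples tolerates only $\eta\le2^{-\Omega(d)}$, even for $\epsilon=1/3$.
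\end{remark}

\begin{remark}[Comparison to prior works]
Shen and Zhang \cite{SZ21} obtained attribute efficiency and linear noise tolerance for homogeneous halfspaces under malicious noise. For general $d$, Diakonikolas, Kane, Kontonis, Liu and Zarifis \cite{DKKLZ24} improved the error $\tilde O_d(\eta^{1/(d+1)})$ of \cite{DKS18} to $O_{c,d}(\eta^{1-c})+\epsilon$ for any $c>0$. They use $n^{O(d)}\poly_{c,d}(1/\epsilon)$ samples. Theorem~\ref{thm:informal} has no loss in the exponent of $\eta$, and its sample size is logarithmic in $n$.
\end{remark}

\begin{remark}[Running time and limitations]
The constant in $n^{O(d)}$ is absolute, but $C_d$ and $1/c_d$ grow quickly with $d$. Our polynomial dependence on $1/\epsilon$ therefore has a higher degree than that of \cite{ZS23}. The coefficient of $K^{2d}\log n$ in the sample size is only $O_d(\epsilon^{-4d-6})$. Like the hypothesis of \cite{DKKLZ24}, and unlike that of \cite{ZS23}, ours can be evaluated efficiently but is not itself a PTF.
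\end{remark}

\subsection{Overview of main techniques}

Write $f^*=\sign(p^*)$. We use boosting, so the task is to gain a constant advantage on the region where the current hypothesis is unsure. This region has Gaussian mass $\Omega(\epsilon)$ and is otherwise arbitrary. On it, $|p^*|$ may range from $\epsilon^d$ to $1$, and a few samples with large $|p^*|$ can outweigh all the others.

\medskip\noindent{\bfseries 1) Structural result: $O_d(\log\frac1\epsilon)$ bits predict the magnitude of a polynomial.}
We encode a point $x$ of the region by a short message that does not depend on any polynomial. For each fixed $p$ of degree $d$, the message usually determines $|p(x)|$ up to a constant factor. The proof is by induction on $d$. A suitable combination $\sum_i\lambda_ip(x_i)$ over independent points has, after a rotation, degree $d-1$ in each vector variable. These variables can then be encoded one at a time. The messages define a partition (Theorem~\ref{thm:partition}).

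\medskip\noindent{\bfseries 2) Algorithmic result: a sparse weak learner that needs no filter.}
Let $t$ be $p^*(x)$ divided by its predicted magnitude. The score $yt+t^2/4$ is at least $|t|$ on a clean sample $(x,y)$, and at least $-1$ on \emph{every} sample. After capping it at $1$, corruption changes its mean by only $O(\eta)$. We maximize a semidefinite relaxation of this score.

The matrices in the relaxation have entrywise $\ell_1$-norm $K^d\poly(1/\epsilon)$, so they can be rounded to $K^{2d}\poly(1/\epsilon)$ entries. The partitions are not sparse, but they depend on the data only through earlier rounded solutions. A whole run thus has a short description, and this bounds the sample size.

\medskip\noindent{\bfseries 3) Lower bound: one cancelled moment hides $2d-1$ degrees.}
If $p^*$ is a sum of many disjoint monomials of degree $d$, it is nearly Gaussian, and its $j$-th Hermite polynomial lies almost entirely in degree $jd$. An adversary who cancels the correlation between the label and $p^*$ leaves almost no signal below degree $2d$.

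\subsection{Related works}

The use of sparsity in the Hermite basis comes from \cite{ZS23}. For sparse halfspaces, a constant malicious noise rate can be tolerated under an additional margin assumption \cite{ZS25}. Without sparsity, error $\eta+\epsilon$ is attainable for PTFs in time $n^{\tilde O(d^2/\epsilon^2)}$ \cite{KSTV26}.

Partitioning a region to restore anti-concentration is the approach of \cite{DKKLZ24}, which uses polynomial decompositions. Partitions were combined with boosting in \cite{DKM26,DIKM26} for multi-index models with label noise. Those partitions are polyhedral and take quasi-polynomial time in $1/\epsilon$, and for our class the resulting exponent of $n$ grows with $K$. We follow the same outline with a different partition.

Smooth boosting was applied to malicious noise in \cite{Ser03}. Our potential, and the option of stepping against the current hypothesis, are from \cite{KK09}. Semidefinite relaxations with an $\ell_1$ constraint appear in robust sparse estimation \cite{BDLS17}. We also use Maurey's sampling argument \cite{Pis81} and rejection sampling from a shared list \cite{HJMR10}.

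Our lower bounds use the moment-matching method of \cite{DKS17}, where a nearly quadratic bound was proved for robust sparse mean estimation. They also use the correlation argument of \cite{FGRVX17}. Oscillating one-dimensional labels, as in Theorem~\ref{thm:sq}(b), underlie the hardness results of \cite{DKPZ21,Tie23}.

\subsection{Roadmap}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} presents the algorithms, Section~\ref{sec:guarantee} analyzes them, and Section~\ref{sec:con} concludes. The appendices contain the deferred proofs.

\section{Preliminaries}\label{sec:prelim}

{\bfseries Conventions.} We take $n\ge2$, $1\le K\le n$, $\epsilon,\delta\in(0,1/2)$ and $\sign(0)=1$. Constants may depend on $d$, but not on $n,K,\epsilon,\delta$. Real arithmetic, exponentiation and Gaussian sampling have unit cost.

\medskip\noindent{\bfseries Probability.} We write $\E_D$, $\E_{\bar S}$ and $\E_{\bar S'}$ for the Gaussian, clean and corrupted averages. If $h$ takes values in an interval of length $L$, then $|\E_{\bar S'}h-\E_{\bar S}h|\le L\eta$. The norms $\|\cdot\|_{L^q}$ are Gaussian.

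\medskip\noindent{\bfseries Polynomials.} Let $\calP_{n,d}$ be the space of polynomials of degree at most $d$ on $\R^n$. Let $m(x)\in\R^M$, $M=\binom{n+d}d$, list its orthonormal Hermite basis, with $m_1\equiv1$. We write $f^*=\sign(p^*)$, where $p^*=v^*\cdot m$ and $\|v^*\|_2=1$. The vector $v^*$ has at most $k:=\binom{K+d}{d}\le(d+1)K^d$ nonzero entries, so $\|v^*\|_1\le\sqrt k$.

\begin{fact}[Hypercontractivity \cite{OD14}; anti-concentration \cite{CW01}]\label{fact}
Let $p\in\calP_{n,d}$ be nonzero. Then $\|p\|_{L^q}\le(q-1)^{d/2}\|p\|_{L^2}$ for $q\ge2$. Also, $\Pr_D(|p|\le t\|p\|_{L^2})\le C_{\rm cw}\,d\,t^{1/d}$ for $t>0$, where $C_{\rm cw}$ is an absolute constant.
\end{fact}

\noindent{\bfseries Reserved symbols.} With $c_0\in(0,1)$ and $C_0\ge1$ from Theorem~\ref{thm:partition} below, set
\[
\mu=\frac\epsilon8,\quad \zeta=\frac{c_0\mu}{20},\quad \Lambda=C_0\sqrt k\,\mu^{-d},\quad \gamma=\frac{3^d\Lambda}{\sqrt\zeta},\quad l_{\max}=\Big\lceil32\Big(\zeta^{-2}+\log\frac2\delta\Big)\Big\rceil .
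\]
Let $\phi(x)$ be $m(x)$ with each entry clipped to $[-\gamma,\gamma]$, and let $\cl(t)$ be $t$ clipped to $[-1,1]$.

\section{Main Algorithms}\label{sec:alg}

Algorithm~\ref{alg:main} maintains a real-valued function $H$, from which we derive
\[
\sigma(x)=\sign(H(x)),\qquad w(x)=e^{-|H(x)|},\qquad \omega(x,y)=\min\{1,e^{-yH(x)}\}.
\]
Thus $\omega(x,y)=w(x)$ if $y=\sigma(x)$, and $\omega(x,y)=1$ otherwise. For $g:\R^n\to[-1,1]$, put $\edge(g)=\E_{\bar S'}[\omega(x,y)\,y\,g(x)]$.

\begin{algorithm}[ht]
\caption{Main Algorithm}\label{alg:main}
\begin{algorithmic}[1]
\STATE Draw $\bar S'$ from $\EX(\eta)$, with $N$ as in \eqref{eq:N}. Set $H\gets0$.
\FOR{phase $l=1$ to $l_{\max}$}
\STATE {\bfseries if} $\Pr_{\bar S'}(\sigma(x)\ne y)\le\epsilon/2$ {\bfseries then return} $\hat f=\sigma$.
\STATE $\pi\gets\textsc{Partition}(w,\mu)$ and $\tilde G\gets\textsc{SparseFit}(\bar S',H,\pi)$.
\STATE Let $g_0(x)=-\sigma(x)$ and $g_1(x)=-\sigma(x)\,\tilde G(x,-\sigma(x))$.
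\STATE {\bfseries if} some $g\in\{g_0,g_1\}$ has $\edge(g)\ge\zeta$ {\bfseries then} $H\gets H+\zeta g$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\textsc{SparseFit}(\bar S',H,\pi)$}
\begin{algorithmic}[1]
\STATE Maximize \eqref{eq:V} subject to \eqref{eq:constraints}, to additive accuracy $\zeta$.
\STATE Round the scores $q_z$ to $\tilde q_z$ by Lemma~\ref{lem:round}.
\STATE {\bfseries return} $\tilde G(x,y)=\sum_z\pi_z(x)\cl(\tilde q_z(x,y))$.
\end{algorithmic}
\end{algorithm}

\subsection{Partitioning}

A \emph{soft partition} with $T$ cells is a tuple of functions $\pi_z=e^{P_z}/\sum_{z'}e^{P_{z'}}$, $z\in[T]$, with $P_z\in\calP_{n,4d}$. Let $\psi(t)=t^2/4-t^4$. This function is bounded below by a positive constant only when $|t|$ is of constant order, and it penalizes large $|t|$ heavily. So the next theorem says that $p$ can be rescaled cell by cell to have constant size and light tails. It is proved in Appendix~\ref{app:partition}.

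\begin{theorem}[Partition]\label{thm:partition}
For every $d$ there are $c_0\in(0,1)$, $C_0\ge1$ and a randomized procedure \textsc{Partition} with the following properties. Given $\mu\in(0,1/2]$ and an oracle for $w:\R^n\to[0,1]$, it uses $n^{O(d)}\mu^{-C_0}$ operations and oracle calls, and outputs a soft partition with $T\le\mu^{-C_0}$ cells. Suppose that $\E_Dw\ge\mu$, and fix $p\in\calP_{n,d}$ with $\|p\|_{L^2}=1$. Then, with probability at least $1/2$, there are $a_1,\dots,a_T\in[0,C_0\mu^{-d}]$ such that
\begin{equation}\label{eq:partition}
\E_D\Big[w\sum_z\pi_z\,\psi(a_zp)\Big]\ge c_0\mu .
\end{equation}
\end{theorem}

We call $\pi$ \emph{successful} if such $a_z$ exist for $p=p^*$. Evaluating $\pi$ requires no calls to $w$. The cost of evaluating $H$ therefore grows only additively from phase to phase.

\subsection{Fitting}

The variables are a vector $u_z\in\R^M$ and a symmetric matrix $A_z$ for each cell, subject to
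\begin{equation}\label{eq:constraints}
A_z\succeq u_zu_z^\top,\qquad \sum_\alpha\max_z|u_{z,\alpha}|\le\Lambda,\qquad\sum_{\alpha,\beta}\max_z|A_{z,\alpha\beta}|\le\Lambda^2 .
\end{equation}
They define the scores $q_z(x,y)=y\,u_z\cdot\phi(x)+\frac14\phi(x)^\top A_z\phi(x)$ and the concave objective
\begin{equation}\label{eq:V}
V=\E_{\bar S'}\Big[\omega\sum_z\pi_z\min\{1,q_z\}\Big]-\frac12\,\E_D\Big[w\sum_z\pi_z\,\phi^\top A_z\phi\Big].
\end{equation}
The second term is linear in the $A_z$, and its coefficients are Gaussian means of known functions bounded by $\gamma^2$. We estimate each within $\zeta/(4T\Lambda^2)$ from Gaussian vectors that we generate ourselves. We then solve the resulting semidefinite program to accuracy $\zeta/2$. In polynomial time and with probability at least $7/8$, this gives a feasible point within $\zeta$ of the maximum of $V$.

\begin{remark}
We do not use the restricted Frobenius norm of \cite{ZS23}. The analysis there bounds the variance of $\langle A,mm^\top-I\rangle$, for sparse $A$ with $\|A\|_F=1$, by a function of $d$ alone. Such a bound fails for $d\ge2$. The polynomial $s^{-1/2}\sum_{i=2}^{s+1}(x_1^2x_i^2-1)$ has this form, and its conditional mean given $x_1$ has variance $2s$.
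\end{remark}

\subsection{Rounding}

Let $G=\sum_z\pi_z\cl(q_z)$, and let $\calE(x)=\sum_{y=\pm1}|\tilde G(x,y)-G(x,y)|$ be the rounding error. The following lemma is proved in Appendix~\ref{app:stat}.

\begin{lemma}\label{lem:round}
A feasible point of \eqref{eq:constraints} can be rounded in randomized polynomial time to a $b$-bit code that determines the functions $\tilde q_z$. With probability at least $3/4$, both $\E_D\calE\le\zeta$ and $\E_{\bar S}\calE\le\zeta$. There are two modes:
\begin{itemize}
\item sparse: $b=O_d(K^{2d}\epsilon^{-4d-2}(\log n+T))$, assuming that $\E_{\bar S}\phi_\alpha^4\le2\cdot9^d$ for all $\alpha$;
\item dense: $b=O_d(n^d\,T\epsilon^{-2}\log(n/\epsilon))$, with no assumption.
\end{itemize}
\end{lemma}

For a sufficiently large constant $C=C(d)$, the sample size is
\begin{equation}\label{eq:N}
N=\Big\lceil C\min\Big\{K^{2d}\Big(\epsilon^{-4d-6}\log\frac n\delta+\epsilon^{-C}\Big),\ n^d\epsilon^{-C}\log\frac n\delta\Big\}\Big\rceil.
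\end{equation}
We use the sparse mode if the first term is the smaller one, and the dense mode otherwise.

\section{Performance Guarantees}\label{sec:guarantee}

Give \textsc{Partition} a separate random tape in each phase. A \emph{history} consists of a list of at most $2/\zeta^2$ updates, a current phase number and a current $b$-bit code. An update is recorded by its phase number, its code, and the choice between $g_0$ and $g_1$. Once the tapes are fixed, a history determines $H,\sigma,w,\pi$ and $\tilde G$ by replaying the updates. No sample is needed for this.

For each history, fix numbers $a_z$ that satisfy \eqref{eq:partition} for $p^*$ if $\pi$ is successful. Otherwise let $a_z=0$. Define
\[
h=w\sum_z\pi_z\min\{1,|a_zp^*|\},\qquad \tilde\Gamma(x)=\max\{0,\tilde G(x,1)+\tilde G(x,-1)\}.
\]

\begin{definition}[Good set]\label{def:good}
The clean set $\bar S$ is \emph{good} for the given tapes if:
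\begin{enumerate}
\item for every history, each of the $[0,1]$-valued functions $\one\{\sigma\ne f^*\}$, $w$, $h$ and $w\tilde\Gamma/2$ has means under $\bar S$ and $D$ that differ by at most $\zeta$;
\item at most a $2\zeta$ fraction of $\bar S$ has $\phi_\alpha(x)\ne m_\alpha(x)$ for some $\alpha$ in the support of $v^*$;
\item in the sparse mode, $\E_{\bar S}\phi_\alpha^4\le2\cdot9^d$ for all $\alpha$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:good}
For any fixed tapes, $\bar S$ is good with probability at least $1-\delta/2$.
\end{proposition}

The proof is in Appendix~\ref{app:stat}. Part~1 covers every history, so it does not matter how the adversary steers the run.

\subsection{Analysis of \textsc{SparseFit}}

In this subsection and the next, $\bar S$ is good and $\eta\le\zeta$.

\begin{lemma}\label{lem:value}
If $\pi$ is successful, the maximum of $V$ is at least $11\zeta$.
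\end{lemma}
\begin{proof}
Take $u_z=a_zv^*$ and $A_z=u_zu_z^\top$. This point satisfies \eqref{eq:constraints}. Since $t+t^2/4\ge-1$ for all real $t$, the first integrand of \eqref{eq:V} lies in $[-1,1]$ at every $(x,y)$.

On a clean sample with no relevant feature clipped, $q_z\ge|a_zp^*|$ and $\omega\ge w$. There the integrand is at least $h$. By Parts~1 and~2 of Definition~\ref{def:good}, the first term of $V$ is at least
\[
\E_{\bar S}h-4\zeta-2\eta\ge\E_Dh-7\zeta .
\]

For the second term, $|\phi_\alpha-m_\alpha|\le m_\alpha^2/\gamma$ and Fact~\ref{fact} give $\|\phi_\alpha-m_\alpha\|_{L^2}\le3^d/\gamma$. Hence $R:=C_0\mu^{-d}\,v^*\cdot(\phi-m)$ has $\|R\|_{L^2}\le3^d\Lambda/\gamma=\sqrt\zeta$. Also, $(u_z\cdot\phi)^2\le\frac32(a_zp^*)^2+3R^2$. The subtracted term is therefore at most $\frac34\E_D[w\sum_z\pi_z(a_zp^*)^2]+2\zeta$.

Finally, $\min\{1,|t|\}\ge t^2-t^4$. So
\[
V\ge\E_D\Big[w\sum_z\pi_z\psi(a_zp^*)\Big]-9\zeta\ge c_0\mu-9\zeta=11\zeta.\qedhere
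\]
\end{proof}

\begin{lemma}\label{lem:edge}
Suppose a feasible point of value $V$ is rounded with $\E_D\calE\le\zeta$ and $\E_{\bar S}\calE\le\zeta$. Then $\edge(g_1)\ge V-8\zeta$.
\end{lemma}
\begin{proof}
If $y\ne\sigma(x)$, then $yg_1(x)=\tilde G(x,y)$. If $y=\sigma(x)$, then $\omega=w$ and $yg_1(x)=-\tilde G(x,-y)\ge\tilde G(x,y)-\tilde\Gamma(x)$. Thus
\[
\edge(g_1)\ge\E_{\bar S'}[\omega\tilde G]-\E_{\bar S'}[w\tilde\Gamma].
\]
We have $\E_{\bar S'}[\omega\tilde G]\ge\E_{\bar S'}[\omega G]-\zeta-2\eta$. Moreover, $\E_{\bar S'}[\omega G]$ is at least the first term of $V$, because $\cl(t)\ge\min\{1,t\}$.

Next, $\cl(s+t)+\cl(s-t)\le2s$ for $s\ge0$. This gives $\tilde\Gamma\le\frac12\sum_z\pi_z\phi^\top A_z\phi+\calE$. By Part~1 of Definition~\ref{def:good},
\[
\E_{\bar S'}[w\tilde\Gamma]\le\E_D[w\tilde\Gamma]+2\zeta+2\eta\le\frac12\E_D\Big[w\sum_z\pi_z\phi^\top A_z\phi\Big]+3\zeta+2\eta .
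\]
The total loss is $4\zeta+4\eta\le8\zeta$.
\end{proof}

\subsection{Analysis of termination}

\begin{lemma}\label{lem:progress}
On any input, Algorithm~\ref{alg:main} updates $H$ at most $2/\zeta^2$ times. If a phase does not return and $\E_Dw<\mu$, then $\edge(g_0)\ge\zeta$.
\end{lemma}
\begin{proof}
Let $\ell(t)=e^{-t}$ for $t\ge0$ and $\ell(t)=1-t$ for $t<0$. Its derivative $-\min\{1,e^{-t}\}$ is $1$-Lipschitz. So an update lowers $\E_{\bar S'}\ell(yH(x))$ by at least $\zeta\edge(g)-\zeta^2/2\ge\zeta^2/2$. This potential starts at $1$ and is nonnegative, which proves the first claim. For the second,
\[
\edge(g_0)\ge\Pr_{\bar S'}(\sigma(x)\ne y)-\E_{\bar S'}w\ge4\mu-(\mu+\zeta+\eta)\ge\zeta.\qedhere
\]
\end{proof}

\subsection{Main results}

\begin{theorem}[PAC guarantees]\label{thm:main}
Let $f^*\in\calH_{d,K}$ and $\eta\le c_0\epsilon/160$. With the sample size \eqref{eq:N}, Algorithm~\ref{alg:main} returns, with probability at least $1-\delta$, a hypothesis with $\Pr_D(\hat f\ne f^*)\le\epsilon$. Its running time, and the time to evaluate $\hat f$, are $n^{O(d)}\epsilon^{-O_d(1)}\poly(\log\frac1\delta)$.
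\end{theorem}
\begin{proof}
The assumption on $\eta$ says that $\eta\le\zeta$. Call a phase \emph{lucky} if the algorithm has returned by that phase, or if the following three events occur:
\begin{enumerate}
\item $\E_Dw<\mu$, or $\pi$ is successful;
\item the program is solved to accuracy $\zeta$;
\item both rounding errors are at most $\zeta$.
\end{enumerate}
Condition on $\bar S$ and $\bar S'$, and suppose that Part~3 of Definition~\ref{def:good} holds. That part does not involve the tapes. Given the past, each phase is then lucky with probability at least $\frac12\cdot\frac78\cdot\frac34>\frac14$. By the Chernoff bound, at least $4/\zeta^2$ phases are lucky, except with probability $\delta/2$. By Proposition~\ref{prop:good} and a union bound, with probability at least $1-\delta$ this happens and $\bar S$ is good.

In that event, every lucky phase before the return makes an update. If $\E_Dw<\mu$, this follows from Lemma~\ref{lem:progress}. Otherwise Lemmas~\ref{lem:value} and~\ref{lem:edge} give $\edge(g_1)\ge11\zeta-\zeta-8\zeta\geq\zeta$. There are at most $2/\zeta^2$ updates, so the algorithm returns. Its output has error at most $\epsilon/2+\eta+\zeta\le\epsilon$.

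To evaluate $H(x)$, apply the updates in order at the single point $x$. This takes time $n^{O(d)}\epsilon^{-O_d(1)}$. The remaining work is polynomial in $M,T,N,l_{\max},\gamma$ and the cost of \textsc{Partition}.
\end{proof}

The proof uses sparsity only through the number $k$ of nonzero Hermite coefficients. It therefore applies to every $p^*\in\calP_{n,d}$ with $k$ such coefficients, with $k^2$ in place of $K^{2d}$.

We turn to lower bounds. For $N\ge1$, the oracle $\mathrm{VSTAT}(N)$ of \cite{FGRVX17} models $N$ samples from a distribution $P$. Given a $[0,1]$-valued query with mean $s$ under $P$, it returns any value within $\max\{1/N,\sqrt{s(1-s)/N}\}$ of $s$.

An \emph{$(A,N,\eta)$-learner} makes at most $n^A$ such queries. It must output $\hat f$ with $\Pr_D(\hat f\ne f^*)\le1/3$, with probability at least $1/2$, whenever $f^*\in\calH_{d,K}$ and $P$ is within total variation distance $\eta$ of the law of $(x,f^*(x))$. The adversary $\EX(2\eta)$ can simulate $N$ draws from such a $P$, except with probability $e^{-\eta N/3}$.

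\begin{theorem}[SQ lower bounds]\label{thm:sq}
Fix integers $d,A\ge1$ and $\eta\in(0,1/10]$. The following hold for all $K\le n$ and every $(A,N,\eta)$-learner.
\begin{enumerate}
\item[(a)] $N\ge c\min\{K^2,n\}^d$, where $c=c(d,A,\eta)>0$.
\item[(b)] If $B\ge1$ is an integer and $\eta\ge3e^{-d/(13B)}$, then $N\ge c\min\{K,\sqrt n\}^{Bd+1}$, where $c=c(d,A,B)>0$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:sq}.

\section{Conclusion}\label{sec:con}

For fixed degree, sparse Gaussian PTFs can be learned in polynomial time with linear tolerance to nasty noise. The dependence of the sample size on $K$ and $n$ matches the SQ lower bound up to one logarithm. We have not determined the best dependence on $\epsilon$. In particular, we do not know whether $C_d=O(d)$ and $c_d=2^{-O(d)}$ are attainable, or whether a proper learner has the same guarantees.

\appendix

\section{Analysis of \textsc{Partition}: Proof of Theorem~\ref{thm:partition}}\label{app:partition}

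\subsection{Sketching schemes}

In this appendix, $\mu\in(0,1/2]$ is arbitrary. A \emph{weight} is a measurable function $w$ from a Euclidean space to $[0,1]$ with Gaussian mean $\E w>0$. The distribution $D_w$ has density $w/\E w$ with respect to the standard Gaussian. If $(x,y)\sim D_w$, then $y$ has density $\E w(\cdot,y)/\E w$, so
\begin{equation}\label{eq:slice}
\Pr\big(\E w(\cdot,y)<\theta\,\E w\big)\le\theta .
\end{equation}

A \emph{coin for $w$}, tossed at $x$, returns an independent bit with mean $w(x)$. To \emph{select} from a list of independent Gaussian vectors, toss the coin at each entry and take the first entry that gives $1$. For an infinite list, the selected entry has law $D_w$. We analyze a finite list as the beginning of an infinite one, and say that it \emph{overflows} if the selected entry lies beyond its end. A list of length $J$ overflows with probability at most $e^{-J\E w}$.

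A \emph{gauge} on a linear space $\calV$ is a map $s:\calV\to[0,\infty]$ given by a formula with gates $\min$ and $+$. Each leaf is either $\infty$ or $|L(p)|$ for a linear functional $L$. If every leaf value grows by at most a factor $c$, then so does the value of the formula.

\begin{definition}
Let $\calV$ be a linear space of functions on $(\R^n)^r$, given for each $n$, with $r$ fixed. A \emph{scheme} of level $\mu$ and cost $C\ge1$ consists of:
\begin{itemize}
\item a random seed $R$, and gauges $s_{R,z}$ on $\calV$ for $z\in[T]$. Here $T\le\mu^{-C}$, and each gauge has at most $C$ leaves. None of these depends on a weight;
\item a randomized encoder that reads $R$ and a point $x$, tosses a coin for a weight $w$ at most $\mu^{-C}$ times, and outputs a message $z\in[T]$.
\end{itemize}
Sampling $R$ and running the encoder must take at most $n\mu^{-C}$ operations.

We call $\calV$ \emph{sketchable} if, for every integer $\kappa\ge1$ and every $\theta\in(0,1)$, there is a $C$ such that for all $n$ and $\mu$ some scheme of level $\mu$ and cost $C$ has the following property. Take any weight $w$ and any $p\in\calV$. Draw $x\sim D_w$ independently of $R$, let $z$ be its message, and put $s=s_{R,z}$. Then:
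\begin{itemize}
\item[(U)] $\xi:=\max\{1,|p(x)|/s(p)\}$ satisfies $\E\xi^\kappa\le C$, where $0/0=0$;
\item[(L)] if $\E w\ge\mu$, then $\Pr(s(p)>C|p(x)|)\le\theta$.
\end{itemize}
\end{definition}

The encoder does not know $p$. Note also that (U) is required for every weight, even one with $\E w<\mu$.

\begin{theorem}\label{thm:sketch}
$\calP_{n,d}$ is sketchable for every $d\ge1$.
\end{theorem}

We prove this after four lemmas. Let $\calV\otimes\calW$ denote the span of the products $p(x)q(y)$ with $p\in\calV$ and $q\in\calW$.

\begin{lemma}\label{lem:product}
If $\calV$ and $\calW$ are sketchable, then so is $\calV\otimes\calW$.
\end{lemma}
\begin{proof}
Take a scheme for $\calV$ with parameters $(2\kappa,\theta/4)$ and level $\theta\mu/4$. Let it have cost $C_1$, seed $R_1$ and $T_1$ messages. Take a scheme for $\calW$ with parameters $(2\kappa,\theta/(4C_1))$ and level $\theta\mu/(4T_1)$. Let it have cost $C_2$ and an independent seed $R_2$.

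\emph{Encoder.} Given $(x,y)\sim D_w$, first encode $x$ with the coin for $w(\cdot,y)$. This gives a message $z_1$ and a gauge $s_1$. Conditionally on $(R_1,z_1)$, the point $y$ has law $D_{w'}$, where
\[
w'(y)=\E_{x'}\big[w(x',y)\Pr(\text{$x'$ is encoded as $z_1$ with seed $R_1$ and weight $w(\cdot,y)$})\big]
\]
and $x'$ is standard Gaussian. A coin for $w'$ is simulated by drawing $x'$, tossing the coin for $w$ at $(x',y)$, and running the first encoder once. Encode $y$ with this coin, obtaining $z_2$ and $s_2$. The message is $(z_1,z_2)$. The number of messages and of coin tosses is $\mu^{-O(1)}$, and the number of operations is $n\mu^{-O(1)}$.

\emph{Gauge.} Let $F\in\calV\otimes\calW$. For each leaf $|L_i|$ of $s_1$, the function $F_i(y):=L_i(F(\cdot,y))$ lies in $\calW$ and depends linearly on $F$. It is determined by $(R_1,z_1)$, because gauges do not depend on the weight. Define $s(F)$ by replacing the $i$-th leaf of $s_1$ with $s_2(F_i)$. This is a gauge with at most $C_1C_2$ leaves.

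\emph{Property (U).} Apply (U) for the first scheme to $F(\cdot,y)$, conditionally on $y$. Apply it for the second scheme to each $F_i$, conditionally on $(R_1,z_1)$. Call the resulting variables $\xi_1$ and $\xi_{2,i}$. Then $\xi\le\xi_1\max_i\xi_{2,i}$, where an empty maximum is $1$. By Cauchy--Schwarz, $\E\xi^\kappa\le\sqrt{C_1\cdot C_1C_2}$.

\emph{Property (L).} Suppose that $\E w\ge\mu$. By \eqref{eq:slice}, $\E w(\cdot,y)$ is below the first level with probability at most $\theta/4$. Given $R_1$, the message $z_1$ has probability $\E w'/\E w$. So $\E w'$ is below the second level with probability at most $\theta/4$. The failures of (L) in the first scheme, and in the second scheme over all leaves, add at most $\theta/4$ each. Outside these events,
\[
s(F)\le C_2\,s_1(F(\cdot,y))\le C_1C_2|F(x,y)|.\qedhere
\]
\end{proof}

An \emph{$r$-tuple scheme} is a scheme whose encoder reads $r$ independent points $x_1,\dots,x_r\sim D_w$.

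\begin{lemma}\label{lem:tuple}
Suppose that for every $\kappa$ there are $r\ge2$ and $\lambda\in\R^r$, with $\lambda_1=1$, such that the following holds. For every $\theta'\in(0,1)$ there is a $C'$ and, for all $n$ and $\mu$, an $r$-tuple scheme for $\calP_{n,d}$ of level $\mu$ and cost $C'$ that satisfies, for all $w$ and $p$:
\begin{itemize}
\item[\rm(U$'$)] $\E\max\{1,|\sum_i\lambda_ip(x_i)|/s(p)\}^\kappa\le C'$;
\item[\rm(L$'$)] if $\E w\ge\mu$, then $\Pr(s(p)>C'\max_i|p(x_i)|)\le\theta'$.
\end{itemize}
Then $\calP_{n,d}$ is sketchable.
\end{lemma}
\begin{proof}
Choose $J$ with $(1-(\theta/4)^{r-1})^J\le\theta/4$, and let $\theta'=\theta/(4J)$. Given $x$, repeat the following $J$ times with independent seeds.

Put $x_1=x$. Select $x_2,\dots,x_r$ from $r-1$ lists of length $\lceil\mu^{-1}\log(r/\theta')\rceil$ stored in the seed. Run the tuple encoder, and send its message together with the $r-1$ list positions. The gauge of this repetition is
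\[
s'(p)+\sum_{i\ge2}|\lambda_ip(x_i)|,
\]
where $s'$ is the tuple gauge. If a list overflows, send a special symbol with gauge $\infty$. The final gauge $s$ is the minimum over all repetitions. The cost is bounded independently of $n$ and $\mu$.

We have $|p(x)|\le|\sum_i\lambda_ip(x_i)|+\sum_{i\ge2}|\lambda_ip(x_i)|$. So $\xi$ is at most the largest of the $J$ variables in (U$'$), and $\E\xi^\kappa\le JC'$.

For (L), let $Q(x)=\Pr_{x'\sim D_w}(|p(x')|\le|p(x)|)$. Then $\Pr(Q(x)<\theta/4)\le\theta/4$. By the choice of $J$, with probability at least $1-\theta/2$ some repetition has $|p(x)|=\max_i|p(x_i)|$. The probability that any repetition overflows or violates the bound in (L$'$) is at most $2J\theta'=\theta/2$. In the remaining case, $s(p)\le(C'+\|\lambda\|_1)|p(x)|$.
\end{proof}

\begin{lemma}\label{lem:affine}
$\calP_{n,1}$ is sketchable.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:tuple} with $j=2\kappa+1$, $r=2j+1$ and $\lambda=(1,-1,0,\dots,0)$.

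\emph{The scheme.} Let $o_0=(1,\dots,1)/\sqrt r$. The encoder draws a uniformly random orthonormal basis $o_1,\dots,o_{2j}$ of $o_0^\perp$ and forms $y_i=\sum_lo_{i,l}x_l$. Put $U=(y_1,\dots,y_j)$. Let $Y$ consist of the basis and the vectors $y_0,y_{j+1},\dots,y_{2j}$.

By rotation invariance of the Gaussian, the law of $U$ given $Y$ is $D_{W_Y}$, where $W_Y(U)=\prod_lw(x_l)$. A coin for $W_Y$ costs $r$ tosses of the coin for $w$. The encoder uses it to select $U'=(y'_1,\dots,y'_j)$ from a list of Gaussian $j$-tuples in the seed, and sends the position. With $\ell=p-p(0)$, the gauge is $s(p)=\sum_{i\le j}|\ell(y_i')|$, or $\infty$ on overflow.

If $\E w\ge\mu$, then \eqref{eq:slice} gives $\Pr(\E W_Y<\theta'\mu^r/3)\le\theta'/3$. So a list of length $\lceil3\log(3/\theta')/(\theta'\mu^r)\rceil$ overflows with probability at most $2\theta'/3$.

\emph{Analysis.} Constant $p$ is trivial, so assume $\ell\ne0$. Let $\rho_1$, $\rho_2$ and $\rho_1'$ be the Euclidean norms of $(\ell(y_i))_{1\le i\le j}$, $(\ell(y_i))_{i>j}$ and $(\ell(y'_i))_{i\le j}$. For $i\ge1$ we have $\ell(y_i)=\sum_lo_{i,l}\,p(x_l)$. Hence $\rho=(\rho_1^2+\rho_2^2)^{1/2}$ is the length of the projection of $(p(x_l))_l$ on $o_0^\perp$. It is almost surely positive, and
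\[
|p(x_1)-p(x_2)|\le\sqrt2\,\rho,\qquad\rho\le\sqrt r\max_l|p(x_l)| .
\]
The basis is uniformly random, so $\rho_1^2/\rho^2$ and $\rho_2^2/\rho^2$ have the $\mathrm{Beta}(j/2,j/2)$ law. Since $2\kappa<j$, the ratios $\rho/\rho_1$ and $\rho/\rho_2$ have $2\kappa$-th moments bounded in terms of $\kappa$. Furthermore, $(U',Y)$ has the law of $(U,Y)$. So $(\rho_1',\rho_2)$ has the law of $(\rho_1,\rho_2)$.

We always have $s(p)\ge\rho_1'$, and therefore
\[
\frac{|p(x_1)-p(x_2)|}{s(p)}\le\sqrt2\cdot\frac\rho{\rho_2}\cdot\frac{\rho_2}{\rho_1'} .
\]
Cauchy--Schwarz gives (U$'$). Without overflow, $s(p)\le\sqrt j\,(\rho_1'/\rho_2)\,\rho$. By Markov's inequality, $\rho_1'/\rho_2$ is bounded by a constant except with probability $\theta'/3$. This gives (L$'$).
\end{proof}

\begin{lemma}\label{lem:rotation}
For every $d\ge2$ there are $r\in\{2,6\}$, an orthogonal $r\times r$ matrix $O$ and $\lambda\in\R^r$, with $\lambda_1=1$, such that $\sum_i\lambda_iO_{ij}^d=0$ for all $j$.
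\end{lemma}
\begin{proof}
For even $d$, take $O=\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ and $\lambda=(1,-1)$.

For odd $d\ge3$, consider the entrywise $d$-th power of the reflection $I-2vv^\top$, where $v$ is a unit vector in $\R^6$. At $v=e_1$ its determinant is $-1$. At $v=\one/\sqrt6$ it equals $3^{-d}((2^d+1)I-\one\one^\top)$, which is positive definite because $2^d>5$. By continuity it is singular for some $v$. Take a nonzero vector $\lambda$ in its left kernel. Permute the rows and rescale so that $\lambda_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
We use induction on $d$, starting from Lemma~\ref{lem:affine}. Let $d\ge2$, and take $r,O,\lambda$ from Lemma~\ref{lem:rotation}. Given independent $x_1,\dots,x_r\sim D_w$, define $y_1,\dots,y_r$ by $x_i=\sum_jO_{ij}y_j$. Then $(y_1,\dots,y_r)\sim D_W$ with $W=\prod_iw(x_i)$. We have $\E W=(\E w)^r$, and a coin for $W$ costs $r$ tosses.

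For $p\in\calP_{n,d}$, let
\[
F_p(y_1,\dots,y_r)=\sum_i\lambda_i\,p\Big(\sum_jO_{ij}y_j\Big).
\]
Let $p_d$ be the homogeneous part of $p$ of degree $d$. The part of $F_p$ of degree $d$ in $y_j$ is $\sum_i\lambda_iO_{ij}^d\,p_d(y_j)=0$. Hence $F_p\in\calP_{n,d-1}^{\otimes r}$. This space is sketchable, by induction and Lemma~\ref{lem:product}.

Use its scheme of level $\mu^r$. The map $p\mapsto F_p$ is linear, so $p\mapsto s(F_p)$ is a gauge on $\calP_{n,d}$. Property (U) for $F_p$ is exactly (U$'$). Property (L) implies (L$'$), because $|F_p|\le\|\lambda\|_1\max_i|p(x_i)|$. Lemma~\ref{lem:tuple} completes the induction.
\end{proof}

\subsection{From a sketch to a soft partition}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Take the scheme of Theorem~\ref{thm:sketch} with $\kappa=4$, $\theta=1/32$ and level $\mu$. Let $C$ be its cost. The procedure draws the seed $R$. Let $\rho_z(x)$ be the probability, given $R$, that $x$ is encoded as $z$.

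\emph{Step 1: the functions $\rho_z$ satisfy \eqref{eq:partition} with room to spare.} By Markov's inequality, with probability at least $3/4$ the seed satisfies
\[
\E[\xi^4\mid R]\le8C,\qquad\Pr(s(p)>C|p(x)|\mid R)\le1/4 .
\]
Fix such a seed. Let $\tau=(\mu/(4C_{\rm cw}d))^d$. Fact~\ref{fact} gives $\Pr_D(|p|<\tau)\le\mu/4$, so $\Pr_{D_w}(|p|<\tau)\le1/4$.

The variable $t=p(x)/\max\{s(p),\tau\}$ therefore has $\E t^4\le8C$ and $\Pr(|t|\ge1/C)\ge1/2$. With $a=(128C^3)^{-1/2}$,
\[
\E\psi(at)\ge\frac{a^2}{8C^2}-8Ca^4=\frac{a^2}{16C^2}=:2c_0 .
\]
Put $a_z=a/\max\{s_{R,z}(p),\tau\}\in[0,1/\tau]$. We have shown that
\begin{equation}\label{eq:rho}
\E_D\Big[w\sum_z\rho_z\psi(a_zp)\Big]\ge2c_0\mu .
\end{equation}

\emph{Step 2: replacing $\rho$ by a soft partition.} Let $\bar m$ list the orthonormal Hermite basis of $\calP_{n,4d}$. For a matrix $\Theta$ with $T$ rows, let $\pi^\Theta$ be the soft partition with $P_z=\Theta_z\cdot\bar m$. Consider
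\[
\mathcal L(\Theta)=\E_D\Big[w\sum_z\rho_z\log(1/\pi_z^\Theta)\Big],\qquad \nabla\mathcal L(\Theta)=\E_D\big[w\,(\pi^\Theta-\rho)\,\bar m^\top\big].
\]
We have $\mathcal L\ge0$ and $\mathcal L(0)\le\log T$. The gradient is $1$-Lipschitz in Frobenius norm. Indeed, the Hessian of log-sum-exp lies between $0$ and $I$, and $\E_D[w\,\bar m\bar m^\top]\preceq I$.

Draw $x\sim D$ and encode it as $z$. Then $w(x)(\pi^\Theta(x)-e_z)\bar m(x)^\top$ is an unbiased estimate of the gradient, with mean squared norm at most $2\binom{n+4d}{4d}$.

Fix $\beta>0$ and start at $\Theta=0$. Repeatedly compute an average $\hat\nabla$ of such estimates, with error at most $\beta/4$. Stop if $\|\hat\nabla\|_F\le\beta$, and otherwise set $\Theta\gets\Theta-\hat\nabla$. Each step lowers $\mathcal L$ by at least
\[
\tfrac12\|\hat\nabla\|_F^2-\tfrac\beta4\|\hat\nabla\|_F\ge\beta^2/4 .
\]
We may therefore cap the number of iterations at $\lfloor4\beta^{-2}\log T\rfloor+1$. By Chebyshev's inequality, $n^{O(d)}\poly(T/\beta)$ draws make all the estimates accurate with probability at least $3/4$. In that case the output $\pi=\pi^\Theta$ has $\|\nabla\mathcal L(\Theta)\|_F\le2\beta$.

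Each $\psi(a_zp)$ lies in $\calP_{n,4d}$ and has $L^2$-norm $O_d(\mu^{-4d})$, by Fact~\ref{fact}. So replacing $\rho$ by $\pi$ changes the left side of \eqref{eq:rho} by $O_d(\beta\sqrt T\mu^{-4d})$. This is at most $c_0\mu$ for a suitable $\beta=\mu^{O_d(1)}$, which does not depend on $p$. Both steps succeed with probability at least $9/16$. It remains to take $C_0$ large enough.
\end{proof}

\section{Statistical Results}\label{app:stat}

\subsection{Proof of Lemma~\ref{lem:round}}

By Markov's inequality, it suffices that $\E_D\calE$ and $\E_{\bar S}\calE$ each have expectation at most $\zeta/8$ over the rounding.

\emph{Sparse mode.} Since $\phi_1\equiv1$, we can write $q_z(x,y)=\sum_{\alpha,\beta}Q^{z,y}_{\alpha\beta}\phi_\alpha(x)\phi_\beta(x)$ with
\[
\sum_{\alpha,\beta}\max_{z,y}|Q^{z,y}_{\alpha\beta}|\le\Lambda+\Lambda^2/4\le2\Lambda^2 .
\]
Choose a probability vector $\nu$ with $2\Lambda^2\nu_{\alpha\beta}\ge\max_{z,y}|Q^{z,y}_{\alpha\beta}|$. Draw $J$ independent pairs $(\alpha_j,\beta_j)\sim\nu$. For each $j,z,y$, draw an independent sign $s_j^{z,y}$ with mean $Q^{z,y}_{\alpha_j\beta_j}/(2\Lambda^2\nu_{\alpha_j\beta_j})$. Set
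\[
\tilde q_z(x,y)=\frac{2\Lambda^2}J\sum_{j=1}^Js_j^{z,y}\phi_{\alpha_j}(x)\phi_{\beta_j}(x).
\]
This estimate is unbiased. Its variance is at most $4\Lambda^4r(x)/J$, where $r=\sum_{\alpha,\beta}\nu_{\alpha\beta}\phi_\alpha^2\phi_\beta^2$. Clipping is $1$-Lipschitz and $\sum_z\pi_z=1$, so the expectation of $\calE(x)$ is at most $4\Lambda^2\sqrt{r(x)/J}$.

The mean of $r$ is at most $2\cdot9^d$ under $D$, by Fact~\ref{fact}, and under $\bar S$, by assumption. So $J=O_d(\Lambda^4/\zeta^2)=O_d(K^{2d}\epsilon^{-4d-2})$ suffices. The code lists the pairs and the signs, using $J(2\lceil\log_2M\rceil+2T)$ bits.

\emph{Dense mode.} Draw uniform vectors $\varsigma_1,\dots,\varsigma_J\in\{\pm1\}^M$. In $q_z$, replace $s=\phi^\top A_z\phi$ by $\hat s=\frac1J\sum_j(\phi^\top A_z^{1/2}\varsigma_j)^2$. At each $x$, this has mean $s$ and variance at most $2s^2/J$.

If $s\le144$, the expected change in $\cl(q_z)$ is at most $36\sqrt{2/J}$. Now let $s>144$, and recall that $|u_z\cdot\phi|\le\sqrt s$. If $\hat s\ge s/2$, both scores are at least $s/8-\sqrt s\ge1$, so their clipped values agree. The event $\hat s<s/2$ has probability at most $8/J$. Thus $J=O(\zeta^{-2})$ makes the expected change at most $\zeta/32$ at every $(x,y)$.

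The $T(J+1)$ vectors $u_z$ and $A_z^{1/2}\varsigma_j$ have norm at most $\Lambda\sqrt M$, and $\|\phi\|_2\le\gamma\sqrt M$. Storing them with $O_d(\log(n/\epsilon))$ bits per entry changes each score by at most another $\zeta/32$. Summing over the two labels gives $\zeta/8$.\qed

\subsection{Proof of Proposition~\ref{prop:good}}

There are $\exp(O(\zeta^{-2}(b+\log l_{\max})))$ histories. For fixed tapes, each defines functions that do not depend on $\bar S$. By Hoeffding's inequality and a union bound, Part~1 fails with probability at most $\delta/6$ once $N$ exceeds a large constant times
\[
\zeta^{-4}(b+\log l_{\max})+\zeta^{-2}\log(1/\delta).
\]

By Chebyshev's inequality, a Gaussian point has a relevant feature clipped with probability at most $k/\gamma^2\le\zeta$. So Part~2 also fails with probability at most $\delta/6$.

For Part~3, $\phi_\alpha^4$ lies in $[0,\gamma^4]$ and has mean at most $9^d$. By the Chernoff bound, the failure probability is at most $M\exp(-9^dN/(3\gamma^4))$. Here $\gamma^4=O_d(K^{2d}\epsilon^{-4d-2})$, so in the sparse mode this is at most $\delta/6$.

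By Lemma~\ref{lem:round} and $T\le\mu^{-C_0}$, the choice \eqref{eq:N} meets all these requirements.\qed

\section{Proof of Theorem~\ref{thm:sq}}\label{app:sq}

Symbols introduced in this appendix are local to it. Densities are taken with respect to $P_0$, the product of the standard Gaussian and a uniform label. Let $\Pi_j$ be the orthogonal projection on polynomials of degree at most $j$.

\subsection{Auxiliary results}

\begin{lemma}\label{lem:embed}
Let $f$ be a degree-$d$ PTF on $\R^r$. Let $1+\Delta$ be a bounded density on $\R^r\times\{\pm1\}$ whose distribution is within total variation distance $\eta\le1/10$ of the law of $(z,f(z))$, for Gaussian $z$. Suppose that $\ell\ge1$ and $\Pi_{\ell-1}\Delta(\cdot,y)=0$ for both $y$. Then every $(A,N,\eta)$-learner has $N\ge c\min\{K,\sqrt n\}^\ell$, where $c>0$ depends only on $r,\ell,A$ and $\|\Delta\|_\infty$.
\end{lemma}
\begin{proof}
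Decrease $K$ if necessary, so that $2K^2\le n$. Since $N\ge1$, we may assume that $K$ exceeds any given constant. Put
\[
K'=\lfloor K/r\rfloor,\quad t=3A+\ell+2<K',\quad\rho=(t/K')^\ell,\quad\chi=\max\{1,\|\Delta\|_\infty^2\}.
\]
We show that $N\le1/(200\chi\rho)$ is impossible.

\emph{The family.} Choose a prime $q\in[n/(2K),n/K]$. Then $q\ge K$ and $n\le q^3$. Index some of the attributes by $[r]\times[K']\times\mathbb F_q$. We use the polynomial designs of \cite{NW94}. For each of the $q^{t+1}$ polynomials $g$ over $\mathbb F_q$ of degree at most $t$, define $z^g(x)\in\R^r$ by
\[
z^g_j(x)=\frac1{\sqrt{K'}}\sum_{i=1}^{K'}x_{j,i,g(i)} .
\]
Let $P_g$ have density $1+\Delta_g$, where $\Delta_g(x,y)=\Delta(z^g(x),y)$. It is within distance $\eta$ of the clean distribution of $f\circ z^g\in\calH_{d,K}$.

Distinct $g$ and $g'$ agree in at most $t$ points. So $z^g$ and $z^{g'}$ are standard Gaussian vectors with cross-covariance $\rho_0I$ for some $\rho_0\in[0,t/K']$. The Hermite expansion of $\Delta$ starts in degree $\ell$. Hence $|\langle\Delta_g,\Delta_{g'}\rangle|\le\chi\rho$, while $\|\Delta_g\|^2\le\chi$.

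\emph{One query.} Let a query have mean $s_0$ under $P_0$ and $s_g$ under $P_g$. Call $g$ \emph{exceptional} if $|s_g-s_0|^2>2\chi\rho\,s_0(1-s_0)$. The query has variance at most $s_0(1-s_0)$ under $P_0$. If there are $E\ge1$ exceptional polynomials, Cauchy--Schwarz gives, with suitable signs,
\[
2\chi\rho E^2<\Big\|\sum_{g\text{ exceptional}}\pm\Delta_g\Big\|^2\le E\chi+E^2\chi\rho .
\]
So $E<1/\rho\le q^\ell$.

For every other $g$ we have $|s_g-s_0|^2\le2\chi\rho\,(s_g(1-s_g)+|s_g-s_0|)$. Therefore
\[
|s_g-s_0|\le\max\Big\{4\chi\rho,\sqrt{4\chi\rho\,s_g(1-s_g)}\Big\},
\]
and $s_0$ is a valid answer of $\mathrm{VSTAT}(N)$ for $P_g$.

\emph{The learner.} Let the oracle answer $s_0$ whenever this is valid. Fix the learner's random bits and follow the run in which every answer is $s_0$. Treat $\one\{\hat f(x)\ne y\}$ as one more query, for which $s_0=1/2$.

At most $(n^A+1)q^\ell\le2q^{t-2}$ polynomials are exceptional for some query. This is at most a quarter of the family. For all the others, the learner follows this run, and
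\[
\Pr_{P_g}(\hat f(x)\ne y)\ge\tfrac12-\sqrt{\chi\rho/2}\ge0.45 .
\]
Its error against the target is then at least $0.45-\eta>1/3$. So for some $g$ it succeeds with probability at most $1/4$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:correct}
For every $F\in L^2$ and $j\ge0$ there is a function $R$ with $\Pi_jR=\Pi_jF$ and $\|R\|_\infty\le3^j\|\Pi_jF\|_{L^2}$.
\end{lemma}
\begin{proof}
H\"older's inequality and Fact~\ref{fact} give $\|p\|_{L^2}\le3^j\|p\|_{L^1}$ when $\deg p\le j$. So on these polynomials, the functional $p\mapsto\E[Fp]$ has norm at most $3^j\|\Pi_jF\|_{L^2}$ with respect to $L^1$. Extend it to all of $L^1$ by the Hahn--Banach theorem, and let $R\in L^\infty$ represent the extension.
\end{proof}

\subsection{Proof of part (a)}

Let $Z\sim\mathcal N(0,1)$. Choose $t_0>0$ with $\frac\eta2\,\E[Z\mid Z>t_0]=(1-\eta)\sqrt{2/\pi}$. This is possible because the conditional mean increases continuously from $\sqrt{2/\pi}$ to infinity. The bounded function
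\[
\Phi(t)=2(1-\eta)\one\{t>0\}+\frac\eta2+\frac\eta2\cdot\frac{\one\{t<-t_0\}}{\Pr(Z<-t_0)}
\]
satisfies $\E\Phi(Z)=1$ and $\E[Z\Phi(Z)]=0$.

On $\R^{dL}$, let $b_i=L^{-1/2}\prod_{j=1}^dz_{i,j}$ and $p_L=\sum_{i=1}^Lb_i$. We claim that, for $y=\pm1$,
\begin{equation}\label{eq:vanish}
\big\|\Pi_{2d-1}\big(\Phi(yp_L)-1\big)\big\|_{L^2}\to0\qquad\text{as }L\to\infty .
\end{equation}

To prove this, fix $\theta>0$. The function $\Phi-1$ is orthogonal to $1$ and $t$. So it is within $\theta$ in $L^2$ of a finite combination $\Psi$ of normalized Hermite polynomials $\mathrm{He}_j$ with $j\ge2$. The variable $p_L$ tends to $Z$ in law, its moments are bounded by Fact~\ref{fact}, and $\Phi$ is continuous almost everywhere. Hence
\[
\limsup_{L\to\infty}\|\Phi(yp_L)-1-\Psi(yp_L)\|_{L^2}\le\theta .
\]
It remains to show that $\Pi_{2d-1}\mathrm{He}_j(p_L)\to0$ for each $j\ge2$.

We use a classical comparison with the elementary symmetric polynomials $e_j(b)$ \cite{RV80}. Let $s_i=\sum_lb_l^i$. The formal identity
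\[
\sum_je_j(b)u^j=\exp(s_1u-s_2u^2/2+s_3u^3/3-\cdots)
\]
expresses $e_j(b)$ as a fixed polynomial in $s_1,\dots,s_j$. At $s_2=1$ and $s_3=\dots=s_j=0$, this polynomial equals $\mathrm{He}_j(s_1)/\sqrt{j!}$. Now $s_1=p_L$, while $s_2\to1$ and $s_i\to0$ for $i\ge3$. These limits hold in $L^2$, and therefore in every $L^q$ by Fact~\ref{fact}. Thus $\|\mathrm{He}_j(p_L)-\sqrt{j!}\,e_j(b)\|_{L^2}\to0$. Finally, $e_j(b)$ is a combination of multilinear monomials of degree $jd\ge2d$, so $\Pi_{2d-1}e_j(b)=0$. This proves \eqref{eq:vanish}.

By \eqref{eq:vanish} and Lemma~\ref{lem:correct}, for some $L=L(d,\eta)$ there are functions $R_y$ with $\|R_y\|_\infty\le\eta/2$ such that
\[
\Delta(z,y):=\Phi(yp_L(z))-1-R_y(z)
\]
satisfies $\Pi_{2d-1}\Delta(\cdot,y)=0$. The function $1+\Delta$ has mean $1$ and is at least $(1-\eta)\cdot2\cdot\one\{yp_L>0\}$. It is therefore the density of a distribution within distance $\eta$ of the law of $(z,\sign p_L(z))$. Apply Lemma~\ref{lem:embed} with $r=dL$ and $\ell=2d$.\qed

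\subsection{Proof of part (b)}

Let $j=Bd$, $\nu=4\sqrt j$ and $F(z)=\sign(\sin\nu z)$ for $z\in\R$. The squared moduli of the Hermite coefficients of $e^{\mathrm iuz}$ are $e^{-u^2}u^{2i}/i!$. Hence $\|\Pi_j\sin(uz)\|_{L^2}^2\le2^je^{-u^2/2}$. The Fourier series $F=\frac4\pi\sum_{l\text{ odd}}\sin(l\nu z)/l$ then gives
\[
\|\Pi_jF\|_{L^2}\le2\cdot2^{j/2}e^{-4j}.
\]
Lemma~\ref{lem:correct} provides $R$ with $\Pi_jR=\Pi_jF$ and $\|R\|_\infty\le2(3\sqrt2\,e^{-4})^j\le e^{-j}$. Set
\[
\Delta(z,y)=y\,\frac{F(z)-R(z)}{1+e^{-j}} .
\]
Then $|\Delta|\le1$ and $\Pi_j\Delta(\cdot,y)=0$. Under the density $1+\Delta$, the point $z$ is Gaussian and $\Pr(y\ne F(z))\le e^{-j}$.

Let $J=\lfloor(d-1)/2\rfloor$. For one choice of sign, the PTF $f=\sign\big(\pm\prod_{|i|\le J}(z-i\pi/\nu)\big)$ agrees with $F$ almost everywhere on $|z|<(J+1)\pi/\nu$. Its degree is at most $d$. Since $J+1\ge d/2$,
\[
\Pr(y\ne f(z))\le e^{-j}+2\exp\Big(-\frac{\pi^2d}{128B}\Big)\le3e^{-d/(13B)}\le\eta .
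\]
Apply Lemma~\ref{lem:embed} with $r=1$ and $\ell=Bd+1$.\qed

\end{document}
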